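\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\HH{\mathcal H}
\newcommand\DD{\mathcal D}
\newcommand\PP{\mathcal P}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\jj{\mathbf j}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}
\setlist[enumerate]{wide,labelindent=0cm,label=\textnormal{(\arabic*)}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\title[Infinite time blow-up at critical mass]{On the infinite time blow-up for the parabolic-parabolic Keller-Segel equation with critical mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Parabolic-parabolic Keller-Segel equation, critical mass, infinite time blow-up}
\subjclass[2020]{35B40, 35B44, 35K45, 35Q92}

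\begin{document}

\begin{abstract}
We study the parabolic-parabolic Keller-Segel equation in the plane with mass $8\pi$, without symmetry or smallness assumptions. When the initial chemo-attractant is a localized perturbation of the Newtonian potential of the cells, we prove for every time scale that all solutions with bounded density and finite second moment blow up in infinite time. They concentrate a steady state at the scale $c(\log t)^{-1/2}$. For a range of weaker far fields, we also find the exact law $c\,t^{\gamma/2}(\log t)^{-\beta/2}$ followed by the scale. The proof treats the system as a parabolic-elliptic equation coupled to a dissipative remainder.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the long-time behavior of the parabolic-parabolic Keller-Segel system in the plane
\begin{equation}\label{KS}
\left\{\begin{aligned}
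\partial_t f&=\Delta f-\Div(f\nabla u),\\
\eps\,\partial_t u&=\Delta u+f,
\end{aligned}\right.
\end{equation}
where $\eps>0$ is a time scale, $f\ge0$ is the density of cells and $u$ is the concentration of the chemo-attractant they release \cite{KS}. The mass of $f$ is conserved, and we fix it at the critical value $8\pi$. This is the mass of the steady states $(Q_{\lambda,\xi},\log Q_{\lambda,\xi})$, where
$$
Q_{\lambda,\xi}:=\frac{8\lambda^2}{\rho^4},\qquad \rho^2:=\lambda^2+|x-\xi|^2,\qquad \lambda>0,\ \xi\in\R^2 .
$$
We call these functions \emph{bubbles}.

For the parabolic-elliptic equation ($\eps=0$), the critical mass problem is well understood. Solutions with finite second moment converge to a Dirac mass as $t\to\infty$ \cite{BCM}. Solutions which concentrate a bubble at the scale $(\log t)^{-1/2}$ were constructed in \cite{GhM} and, without radial symmetry, in \cite{DDDMW}. Buseghin and Collot \cite{BC} recently proved that this law is universal, and they suggest that \eqref{KS} could have similar properties.

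Much less is known when $\eps>0$. Global existence was obtained in \cite{CC} below the critical mass, and in \cite{Mi,Ho1} at the critical mass. Even below $8\pi$, boundedness was proved only lately, for radial solutions \cite{Ho2}. When $\eps$ is large, self-similar solutions of mass $8\pi$ exist \cite{BCD}. Apart from such diffusive solutions, we know of no description of the critical dynamics, and of no example of infinite time blow-up. One obstacle is that the second moment, whose conservation selects the scale when $\eps=0$, no longer obeys a closed equation.

\smallskip
We consider initial densities such that
\begin{equation}\label{f0}
0\le f_0\in L^\infty,\qquad \int f_0=8\pi,\qquad \int|x|^2f_0<\infty .
\end{equation}
Let $\kappa:=-\frac1{2\pi}\log|\cdot|$. The far field of the chemo-attractant is measured by a parameter $\alpha\in[0,1]$ through the condition
\begin{equation}\label{u0}
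\nabla u_0\in L^\infty,\qquad Z_0:=\nabla u_0-(1-\alpha)\nabla\kappa*f_0\in L^2,\qquad \widehat{Z_0}\in L^\infty .
\end{equation}
It holds for $u_0=(1-\alpha)\kappa*f_0+v_0$ and for $u_0=-4(1-\alpha)\log\la x\ra+v_0$, whenever $\nabla v_0\in L^1\cap L^\infty$. Thus $\alpha=0$ corresponds to the far field of the steady states and of the parabolic-elliptic equation, and $\alpha=1$ to a localized $u_0$. Our main result is the following.

\begin{theo}\label{th1}
Let $\eps>0$ be arbitrary and assume \eqref{f0}--\eqref{u0} with $\alpha=0$. The solution to \eqref{KS} is global, and there are $V_\infty>0$, $\lambda(t)>0$ and $\xi(t)\in\R^2$ such that, as $t\to\infty$,
$$
\|f-Q_{\lambda,\xi}\|_{L^1}\le t^{-\frac12+o(1)},\qquad \lambda^2\|f-Q_{\lambda,\xi}\|_{L^\infty}\to0,\qquad |\xi|\le t^{o(1)},\qquad
\lambda^2\sim\frac{V_\infty}{8\pi\log t}.
$$
In particular $\|f(t)\|_{L^\infty}\sim 64\pi V_\infty^{-1}\log t$. The number $V_\infty$ is the limit of $\int f|x-\xi|^2$.
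\end{theo}

The proof also shows how the far field selects the scale. We set
$$
\gamma:=2\alpha\eps,\qquad a(z):=4\alpha(1-e^{-\eps z/4}).
$$
For $\gamma>0$, we denote by $p$ the unique bounded solution on $[0,\infty)$ to
\begin{equation}\label{ode}
4zp''+(2a-z)p'+(2a'-\gamma)p=0,\qquad p(0)=1 .
\end{equation}
We shall see that $k:=-p'(0)>0$. For $\gamma=0$ we put $p:=1$ and $k:=0$.

\begin{theo}\label{th2}
Assume \eqref{f0}--\eqref{u0} with $0<\gamma<1$. The solution is global, and there are $c_\infty>0$, $\lambda(t)$ and $\xi(t)$ such that $\|f-Q_{\lambda,\xi}\|_{L^1}\le t^{\frac{\gamma-1}2+o(1)}$, $\lambda^2\|f-Q_{\lambda,\xi}\|_{L^\infty}\to0$ and
$$
\lambda(t)^2\sim c_\infty\,t^{\gamma}(\log t)^{-\beta},\qquad \beta:=1+\frac{2\eps\gamma+4k}{1-\gamma}.
$$
\end{theo}

Theorem~\ref{th1} extends the law of \cite{BC} to every $\eps>0$. Theorem~\ref{th2} shows that this law is lost as soon as the far field is weakened. We do not treat the case $\gamma\ge1$ and we do not prove that $\xi(t)$ converges. Our bound on $f-Q_{\lambda,\xi}$ is weaker than the one obtained in \cite{BC} for $\eps=0$.

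\smallskip
Our starting point is the idea of Alvarez Borges, Carrapatoso and Mischler \cite{ACM}, who prove the local stability of the subcritical self-similar profiles for small $\eps$. They replace $u$ by
$$
w:=u-\kappa*f ,
$$
so that $f$ solves the parabolic-elliptic equation with an extra drift $\nabla w$, while $w$ solves a heat equation without the singular source $f/\eps$. The stability of the parabolic-elliptic problem is then combined with the dissipation of $w$. Here $\eps$ is not small, and the small parameter is $\lambda^2/t$, which the dynamics itself provides. Three further arguments are needed: (1) a nonlinear inequality between the parabolic-elliptic free energy and its dissipation, which replaces the spectral gap; (2) a logarithmic gain for the displacement of the bubble; (3) the observation that the contribution of the dissipative part of $w$ to the virial identity is, at main order, the time derivative of $-16\pi\eps\lambda^2$.

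Section~\ref{sec:FI} contains the functional inequalities. In Section~\ref{sec:En} we prove the energy estimates and global existence. Section~\ref{sec:Mom} gives rough upper and lower bounds on the moments, and Section~\ref{sec:Vir} a precise virial identity. Both theorems are proved in Section~\ref{sec:Proof}.

We write $\|\cdot\|_q$ for the norm of $L^q(\R^2)$, $\la x\ra:=(1+|x|^2)^{1/2}$, and $A\simeq B$ when $A\lesssim B\lesssim A$. From Section~\ref{sec:En} on, constants may depend on the solution, and $c$ denotes small positive constants. We also set
$$
\ell(r):=\log(e+1/r),\qquad \Theta(r):=r\,\ell(r)^{1/10}.
$$
The function $\Theta$ is increasing, and $\Theta(Kr)\le K\Theta(r)$ for $K\ge1$.

\section{Functional inequalities}\label{sec:FI}

Let $\PP$ be the set of functions satisfying \eqref{f0}. For $f\in\PP$ and a bubble $Q$, we define $H(f|Q):=\int f\log(f/Q)$ and
$$
\HH(f):=H(f|Q)-\tfrac12\|\nabla\kappa*(f-Q)\|_2^2,\qquad \DD(f):=\|2\nabla\sqrt f-\sqrt f\,\nabla\kappa*f\|_2^2 .
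$$
Since $\log Q-\kappa*Q$ is constant, $\HH(f)$ equals $\int f\log f-\frac12\int f\,\kappa*f$ up to a numerical constant, and does not depend on $Q$. We shall use the classical bounds
\begin{equation}\label{ent}
\|f-Q\|_1^2\lesssim\|\sqrt f-\sqrt Q\|_2^2\le H(f|Q),\qquad \int f\psi\le H(f|Q)+\int Q(e^\psi-1).
\end{equation}
Let $S(y):=\la y\ra^{-2}(2y,1-|y|^2)$ be the inverse stereographic projection. The map $x\mapsto S((x-\xi)/\lambda)$ is conformal and sends $Q_{\lambda,\xi}\,dx/8\pi$ to the uniform probability $\sigma$ on the sphere. The first lemma follows the argument of Carlen \cite{Ca}.

\begin{lem}\label{lem:stab}
For any $f\in\PP$, there is a bubble $Q$ such that $H(f|Q)\le3\HH(f)$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
We have $e^{\kappa*f}\simeq\la x\ra^{-4}$. Hersch's lemma \cite{He} provides $(\lambda,\xi)$ such that $\int e^{\kappa*f}S((x-\xi)/\lambda)\,dx=0$. Let $Q:=Q_{\lambda,\xi}$ and $\phi:=\kappa*(f-Q)$, so that $Qe^\phi$ is proportional to $e^{\kappa*f}$. By \cite{GuM}, one has $\log\int e^\phi d\sigma-\int\phi\,d\sigma\le\frac18\int|\nabla\phi|^2d\sigma$ whenever $e^\phi\sigma$ has zero barycenter. Together with Jensen's inequality, this gives
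$$
H(f|Q)\ge\int f\phi-8\pi\log\Big(\frac1{8\pi}\int Qe^\phi\Big)\ge\int(f-Q)\phi-\frac14\|\nabla\phi\|_2^2=\frac34\|\nabla\phi\|_2^2 .
$$
Hence $\HH(f)=H(f|Q)-\frac12\|\nabla\phi\|_2^2\ge\frac13H(f|Q)$.
\end{proof}

\begin{lem}\label{lem:near}
Let $f\in\PP$, $Q=Q_{\lambda,\xi}$ and $H:=H(f|Q)\le H_0$. The following hold with constants depending on $H_0$.
\begin{enumerate}
\item If $\int_{B(x_1,r)}f\ge4\pi$, then $\lambda+|\xi-x_1|\lesssim r$.
\item If $R\ge2\lambda$, then $\lambda^2\log(R/\lambda)\lesssim\int f\min(|x-\xi|^2,R^2)+R^2H$.
\item Let $Z\in H^1$ and $\overline Z:=\frac1{8\pi}\int QZ$. For a fixed $b\in[0,2)$,
$$
\int f|Z-\overline Z|^2\lesssim\|\nabla Z\|_2^2,\qquad \int Q|x-\xi|^b|Z-\overline Z|\lesssim\lambda^b\|\nabla Z\|_2 .
$$
\item If moreover $0\le h\le|x-\xi|$ and $M_h:=\lambda+(\int fh^2)^{1/2}$, then
$$
\int|f-Q|\,h\lesssim H^{2/5}M_h,\qquad \int|f-Q|\,h\,|Z-\overline Z|\lesssim H^{2/5}M_h\|\nabla Z\|_2 .
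$$
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:near}]
Taking for $\psi$ in \eqref{ent} a large multiple of $\mathbf 1_{B(x_1,r)}$ gives $\int_{B(x_1,r)}Q\gtrsim1$. Then (1) follows from $Q\le\min(8\lambda^{-2},2|x-\xi|^{-2})$. With $g:=\sqrt f-\sqrt Q$, (2) follows from $Q\le2f+2g^2$.

For (3) and (4) we argue as for weighted Pinsker inequalities \cite{BV}. Assume $\overline Z=0$ and $\|\nabla Z\|_2=1$. The Moser-Trudinger inequality on the sphere \cite{Mo} gives $\int Qe^\Xi\lesssim1$ for $\Xi:=c|Z|^2$. Hence $\int Q|x-\xi|^b(1+|Z|)^q\lesssim\lambda^b$ for $b<2$ and $q<\infty$. The function $f^\flat:=f\mathbf 1_{f>4Q}$ satisfies $\int f^\flat\lesssim\int f^\flat\log(f/Q)\lesssim H$. Distinguishing whether or not $f\ge Qe^{\Xi/2}$, we get
$$
\int f^\flat\Xi\le2\int f^\flat\log\frac fQ+\Big(\int f^\flat\Big)^{4/5}\Big(\int Qe^{\Xi/2}\Xi^5\Big)^{1/5}\lesssim H^{4/5}.
$$
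We conclude with $f\le4Q+f^\flat$, $|f-Q|\le f^\flat+3|g|^{4/5}Q^{3/5}$ and H\"older's inequality.
\end{proof}

We next control the distance to the bubbles by the dissipation, with a compactness argument in the spirit of \cite{BE}.

\begin{prop}\label{prop:coer}
There is $\delta_0>0$ such that, for any $f\in\PP$ with $\DD(f)\le\delta_0\|f\|_2^2$, one can find $(\lambda,\xi)$ for which $g:=\sqrt f-\sqrt{Q_{\lambda,\xi}}$ satisfies
$$
\|g\|_2\le1,\qquad\lambda\|f\|_2\simeq1,\qquad\|\nabla g\|_2^2+\|g/\rho\|_2^2\lesssim\DD(f).
$$
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:coer}]
Otherwise there are $f_n$ with $\DD(f_n)\le\|f_n\|_2^2/n$ for which the conclusion fails with constants $n$. By scaling, we assume $\|f_n\|_2=1$.

\smallskip\noindent{\sl Step 1.} We have $\DD(f)=4\|\nabla\sqrt f\|_2^2-2\|f\|_2^2+\int f|\nabla\kappa*f|^2$. Thus $\sqrt{f_n}$ is bounded in $H^1$, with unit $L^4$ norm. By Lions' lemma \cite{Li}, after translations, a subsequence converges weakly to some $\sqrt f\ne0$. The fields $\nabla\kappa*f_n$ converge locally uniformly, so that $2\nabla\sqrt f=\sqrt f\,\nabla\kappa*f$. Therefore $f>0$, $-\Delta\log f=f$ and $\int f\le8\pi$. By the theorem of Chen and Li \cite{CL}, such a function is a bubble. As its mass is $8\pi$, $\sqrt{f_n}$ converges in $L^2\cap L^4$.

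We rescale so that the limit is $Q:=Q_{1,0}$. We minimize $\|\sqrt{f_n}-\sqrt{Q_{\lambda,\xi}}\|_{L^2(B_1)}$ near $(1,0)$, and rescale again so that the minimizer is $(1,0)$. With $q:=\sqrt Q$, the functions $g_n:=\sqrt{f_n}-q$ tend to $0$ in $L^2$. They are orthogonal to the three derivatives $\partial_{\lambda,\xi}\sqrt{Q_{\lambda,\xi}}$ at $(1,0)$, on balls which converge to $B_1$. The first two conclusions hold for large $n$, so that $N_n^2:=\|\nabla g_n\|_2^2+\|g_n/\la x\ra\|_2^2>n\DD(f_n)$.

\smallskip\noindent{\sl Step 2.} Setting $\mathcal Ag:=2\nabla g+4x\la x\ra^{-2}g-2q\nabla\kappa*(qg)$, we have
$$
2\nabla\sqrt{f_n}-\sqrt{f_n}\,\nabla\kappa*f_n=\mathcal Ag_n-2g_n\nabla\kappa*(qg_n)-(g_n+q)\nabla\kappa*g_n^2 .
$$
Since $\|g_n/\la x\ra\|_{H^1}\lesssim N_n$, we get $\|\nabla\kappa*(qg_n)\|_\infty\lesssim\|qg_n\|_{3/2}+\|qg_n\|_3\lesssim N_n$. By the Hardy-Littlewood-Sobolev and Gagliardo-Nirenberg inequalities,
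$$
\|g_n\nabla\kappa*g_n^2\|_2\lesssim\|g_n\|_4\|g_n\|_{8/3}^2\lesssim\|g_n\|_2^2N_n .
$$
Using $\la y\ra\le\la x\ra+|x-y|$ in the convolution, we also have
$$
\|q\nabla\kappa*g_n^2\|_2\lesssim\|q\|_2\|g_n^2/\la x\ra\|_1+\|\la x\ra q\|_4\|g_n^2/\la x\ra\|_{4/3}\lesssim\|g_n\|_2N_n .
$$
Hence $\bar g_n:=g_n/N_n$ satisfies $\|\mathcal A\bar g_n\|_2\to0$.

\smallskip\noindent{\sl Step 3.} Along a subsequence, $\bar g_n\to\bar g$ in $L^2_{\rm loc}$ and $q\bar g_n\to q\bar g$ in $L^{3/2}\cap L^3$. Thus $\mathcal A\bar g=0$, and $\psi:=\bar g/q$ solves $\Delta\psi+Q\psi=0$ with $\int\psi^2\la x\ra^{-6}<\infty$. In the angular mode $j\ge0$, the regular solution is $r^j(j+\frac{1-r^2}{1+r^2})$. The integrability condition excludes $j\ge2$, and the modes $j=0,1$ give the three derivatives above. By orthogonality $\bar g=0$. It follows that
$$
4\|\nabla\bar g_n\|_2^2+16\|\bar g_n/\la x\ra\|_2^2=\|2\nabla\bar g_n+4x\la x\ra^{-2}\bar g_n\|_2^2+32\|\bar g_n/\la x\ra^2\|_2^2\to0,
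$$
whereas the left-hand side is at least $4$.
\end{proof}

\begin{prop}\label{prop:loj}
For any $\delta>0$ there is $C_\delta$ such that, for all $f\in\PP$, $R>0$ and $x_1\in\R^2$,
$$
\HH(f)\le\delta R^2\DD(f)+C_\delta\,\Theta(\Lambda),\qquad\Lambda:=\int f\log\Big(1+\frac{|x-x_1|^2}{R^2}\Big).
$$
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:loj}]
We may take $R=1$ and $x_1=0$. By Jensen's inequality,
$$
\HH\le H(f|Q_{1,0})\le C\log(e+\|f\|_2^2)+2\Lambda .
$$
If $\Lambda\le1$, half of the mass lies in $B(0,\sqrt\Lambda)$, so that $\|f\|_2^{-2}\lesssim\Lambda$. The claim is thus clear when $\|f\|_2$ is bounded. It is also clear when $\|f\|_2$ is large and $\DD\ge\delta_0\|f\|_2^2$. We may therefore use Proposition~\ref{prop:coer}, with $\lambda$ as small as we wish in terms of $\delta$. We assume $\DD>0$, since otherwise $\HH=0$.

Set $Q:=Q_{\lambda,\xi}$, $L:=\log(1/\lambda)$ and $\nu:=\lambda^2L$. We have $\lambda^2\lesssim\Lambda$ and $\int_{B(\xi,\lambda)}f\ge(\sqrt{4\pi}-1)^2$. Hence $\log(1+\lambda^2+|\xi|^2)\lesssim\Lambda$, and then $\int f\log(1+\rho^2)\lesssim\Lambda$. Integrating $Q\rho^2\le2(f+g^2)\rho^2$ over $\{\rho^2\le\lambda\}$ yields
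\begin{equation}\label{nu}
\nu\lesssim\Lambda+\lambda^2\DD .
\end{equation}
Since $f$ and $Q$ have the same mass, splitting at $\rho=1$ gives
$$
\|g\|_2^2=-2\int g\sqrt Q\lesssim\lambda\sqrt{L\DD}+\lambda\|g\|_2,\qquad\text{so that}\qquad\|g\|_2^2\lesssim\sqrt{\nu\DD}+\nu .
$$
Next, $r\log r-r+1\lesssim(\sqrt r-1)^2\log(e+(\sqrt r-1)^2)$ implies
$$
\HH\le H(f|Q)\lesssim\int g^2\Big[\log\Big(e+\frac{g^2}\DD\Big)+\log\Big(e+\frac\DD{\lambda^2}\Big)+\log(1+\rho^2)\Big].
$$The first term is $O(\|g\|_2^2)$, by Jensen's inequality and $\|g\|_4^4\lesssim\|g\|_2^2\DD$. The last one is $O(\Lambda+\nu)$, because $g^2\le f+Q$. With $X:=\DD/\nu$, we obtain
$$
\HH\lesssim\Lambda+\nu(1+\sqrt X)\log(e+XL)\lesssim\Lambda+\nu(1+X)^{6/11}L^{1/22}.
$$
By Young's inequality, $\HH\le\frac\delta2\DD+C\Lambda+C_\delta\nu L^{1/10}$. By \eqref{nu}, either $\nu\lesssim\Lambda$, and then $\nu L^{1/10}\lesssim\Theta(\Lambda)$, or $\nu\lesssim\lambda^2\DD$, and then $C_\delta\nu L^{1/10}\le\frac\delta2\DD$ because $\lambda$ is small.
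\end{proof}

\section{Energy estimates}\label{sec:En}

From now on we assume \eqref{f0}--\eqref{u0} and $0\le\gamma<1$. The usual fixed point argument for $(f,\nabla u)$ in $(L^1\cap L^\infty)\times L^\infty$ gives a unique maximal solution on $[0,T_*)$, and $\|f\|_\infty$ is unbounded if $T_*<\infty$. For $t>0$ the solution is smooth, $f(t)$ is positive and belongs to $\PP$, and the standard entropy computations are justified as in \cite{CC}. By scaling we assume $T_*>2$, and we work with $t\ge1$.

\subsection{The modified system}
The function $\Delta w$ has mass $8\pi\alpha$. We remove the corresponding heat kernel by setting
$$
W(t,x):=\int_0^{|x|}a(r^2/t)\frac{dr}r,\qquad\omega:=w-W .
$$
Indeed $\Delta W=\frac\gamma te^{-\eps|x|^2/4t}$ solves $\eps\partial_t\Delta W=\Delta^2W$. When $\alpha=0$ we have $W=0$, and $\omega$ is the unknown of \cite{ACM}. We note that $0\le a(z)\le\min(4,\gamma z/2)$, $0\le W\le\gamma|x|^2/4t$, $|\nabla W|\lesssim|x|/t$ and $|\nabla^jW|\lesssim t^{-j/2}$ for $j=1,2,3$. As a consequence,
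\begin{equation}\label{Wshift}
|\nabla W(x)-\nabla W(x-x_1)-\nabla W(x_1)|\lesssim t^{-3/2}|x_1||x-x_1| .
\end{equation}
With $\jj:=\nabla\log f-\nabla\kappa*f-\nabla W-\nabla\omega$, the system \eqref{KS} becomes
$$
\partial_tf=\Div(f\jj),\qquad\partial_t\nabla\omega=\tfrac1\eps\nabla\Delta\omega-\nabla\kappa*\Div(f\jj).
$$
In particular, for any smooth compactly supported $\psi(t,\cdot)$,
\begin{equation}\label{weak}
\frac d{dt}\int(\Delta\omega-f)\psi=\frac1\eps\int\Delta\omega\,\Delta\psi+\int(\Delta\omega-f)\partial_t\psi .
\end{equation}
We introduce
$$
E:=\HH(f)+\tfrac12\|\nabla\omega\|_2^2,\qquad D:=\int f|\jj|^2+\tfrac1\eps\|\Delta\omega\|_2^2,\qquad I:=\int f|x|^2,
$$
as well as $I^*(t):=\sup_{[0,t]}I$, $\theta:=I^*/t$ and $d:=(D+I^*/t^2)^{1/2}$.

\begin{lem}\label{lem:apriori}
We have $\nabla\omega\in H^1$ and, for any $\delta>0$,
\begin{equation}\label{split}
\|\nabla\omega\|_2^2\le\delta t\|\Delta\omega\|_2^2+C\delta^{-1}\theta .
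\end{equation}
Moreover
\begin{equation}\label{apriori}
\sup_{[1,T_*)}\Big(E+\frac It\Big)+\int_1^{T_*}\Big(D+\frac I{t^2}\Big)dt<\infty .
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
By Duhamel's formula,
$$
\widehat{\Delta\omega}(t,\eta)=\widehat f(t,\eta)+e^{-t|\eta|^2/\eps}\big(\widehat{\Delta u_0}-8\pi\alpha\big)-\int_0^t\frac{|\eta|^2}\eps e^{-(t-t')|\eta|^2/\eps}\widehat f(t',\eta)\,dt'.
$$
We have $|\widehat f-8\pi|\lesssim|\eta|\sqrt I$, and $\widehat{\Delta u_0}=-8\pi(1-\alpha)+O(|\eta|)$ by \eqref{u0}. The constant terms cancel, so that $|\widehat{\Delta\omega}|\lesssim|\eta|\sqrt{I^*}$. Since $\Delta\omega\in L^2$ by parabolic smoothing, splitting the frequencies at $|\eta|^2=1/(\delta t)$, as in \cite{Sc}, gives \eqref{split}.

We next compute
$$
\HH'=-\int f\jj\cdot(\jj+\nabla W+\nabla\omega),\qquad\frac12\frac d{dt}\|\nabla\omega\|_2^2=-\frac1\eps\|\Delta\omega\|_2^2+\int f\jj\cdot\nabla\omega .
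$$
Since $\partial_tW=-a(|x|^2/t)/2t$, it follows that
\begin{equation}\label{energy}
\frac d{dt}\Big(E-\int fW\Big)=-D+\frac1{2t}\int f\,a(|x|^2/t)\le-D+\frac{\gamma I}{4t^2}.
\end{equation}
We also have $|I'|=2|\int f\,x\cdot\jj|\le2\sqrt{ID}$. Hence $\mathcal G:=E-\int fW+I/2t$ satisfies
$$
\mathcal G'\le-D+\frac{\sqrt{ID}}t-\frac{2-\gamma}4\frac I{t^2}\le-c\Big(D+\frac I{t^2}\Big),
$$
because $\gamma<1$. We conclude since $\mathcal G\ge E+I/4t$ and $E\ge0$.
\end{proof}

At each time we let $Q=Q_{\lambda,\xi}$ be a bubble with $H(f|Q)\lesssim\HH$, as given by Lemma~\ref{lem:stab}. Lemma~\ref{lem:near} applies uniformly in time, and yields
\begin{equation}\label{basic}
\lambda+|\xi|\lesssim\sqrt I,\qquad\|\nabla u-\nabla\kappa*Q-\nabla W\|_2^2\lesssim E,\qquad|\overline{\nabla\omega}|^2+\DD(f)\lesssim D+I/t^2 .
\end{equation}
The second bound uses $\|\nabla\kappa*(f-Q)\|_2^2\le2H(f|Q)$. For the third one, we observe that $\jj+\nabla W+\nabla\omega=\nabla\log f-\nabla\kappa*f$ has zero mean with respect to $f$. This bounds $\int f\nabla\omega$, and we then apply Lemma~\ref{lem:near}-(3) to $Z=\nabla\omega$.

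\subsection{Global existence}
The next inequality is a variant of Nash's argument for lower bounds on the heat kernel \cite{Na}.

\begin{lem}\label{lem:nash}
Let $\phi(t,\cdot)$ be probability densities such that $\sqrt\phi$ is smooth with compact support and $\partial_t\phi+\Div(\phi\mathbf v)=0$. Then $\mathcal N:=\int\phi\log(\phi/f)$ satisfies
$$
\mathcal N'\le\frac14\int\phi\,|\nabla\log\phi+\mathbf v-\nabla u|^2,\qquad\int_{\operatorname{supp}\phi}f\ge e^{-\mathcal N}.
$$
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:nash}]
With $P:=\nabla\log(\phi/f)$, an integration by parts gives $\mathcal N'=\int\phi\,P\cdot(\nabla\log\phi+\mathbf v-\nabla u-P)$. The second bound is Jensen's inequality.
\end{proof}

\begin{lem}\label{lem:reg}
If $T<T_*$, $T-r^2\ge\max(1,r^2)$ and $\lambda\ge r$ on $[T-r^2,T]$, then $r^2f(T,r\,\cdot)$ is bounded in $C^{1/2}(\R^2)$, uniformly in $T$ and $r$.
\end{lem}

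\begin{proof}[Proof of Lemma~\ref{lem:reg}]
The bounds on $E$ and $\int D$ are scale invariant, so we may take $r=1$. Then $Q\le8$, whence $\int f\log_+f\lesssim1$. Also $\int_{T-1}^T\|\Delta w\|_2^2\lesssim1$. The entropy bound implies $\int f^3\le\frac12\|\nabla f\|_2^2+C$, by applying $\|v\|_3^3\lesssim\|v\|_1\|\nabla v\|_2^2$ to $v=(f-K)_+$ with $K$ large. By the Ladyzhenskaya and Nash inequalities,
$$
\frac d{dt}\|f\|_2^2=-2\|\nabla f\|_2^2+\int f^3-\int f^2\Delta w\le-c\|f\|_2^4+C+C\|\Delta w\|_2^2\|f\|_2^2 .
$$
Thus $\|f\|_2\lesssim1$ on $[T-\frac34,T]$. By \eqref{basic}, $\nabla u(T-\frac34)$ is bounded in $L^2+L^\infty$. Duhamel's formula then bounds $\nabla u$ in $L^4+L^\infty$ on $[T-\frac12,T]$. This drift is subcritical, and linear parabolic smoothing bounds successively $\|f\|_\infty$, $\|\nabla u\|_\infty$ and $\|f\|_{C^{1/2}}$ on shorter intervals.
\end{proof}

\begin{prop}\label{prop:energy}
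The solution is global, $\theta(t)\to0$ as $t\to\infty$, and for $T\ge2$
\begin{equation}\label{decay}
\sup_{[T/2,T]}E+\int_{T/2}^Td^2\,dt\lesssim\Theta(\theta(T)).
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Suppose $T_*<\infty$. By \eqref{apriori} and \eqref{basic}, $\lambda+|\xi|\le R$ for some $R$, and $\nabla u$ is bounded in $L^2(A)$, where $A:=\{2R\le|x|\le3R\}$. Lemma~\ref{lem:nash}, with a fixed $\phi$ supported in $A$, gives $\int_Af\gtrsim1$. By \eqref{ent}, $\int_AQ\gtrsim1$, and hence $\lambda\gtrsim1$. Lemma~\ref{lem:reg} then bounds $\|f\|_\infty$, a contradiction.

Since $|(\sqrt I)'|\le\sqrt D$, the oscillation of $\sqrt I$ on $[T/2,T]$ is $o(\sqrt T)$. With \eqref{apriori}, this gives $I=o(t)$, so that $\theta\to0$.

By Proposition~\ref{prop:loj} with $R^2=t$, \eqref{split} and \eqref{basic}, we have $3E\le\frac12tD+C\Theta(\theta)$. Therefore \eqref{energy} yields
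$$
\frac d{dt}\Big[t^3\Big(E-\int fW\Big)\Big]+\frac12t^3D\lesssim t^2\Theta(\theta(t))\le tT\,\Theta(\theta(T)),\qquad1\le t\le T .
$$
We integrate, and we use $\int fW\le\theta$ and $\theta(T)\ge I(0)/T$.
\end{proof}

\section{Estimates for the moments}\label{sec:Mom}

We denote by $\bar x:=\frac1{8\pi}\int xf$ the center of mass, and we set $m(t):=2\int f\,a(|x-\bar x|^2/t)$, so that $m\le\gamma I/t$. By Lemma~\ref{lem:near}-(4) and \eqref{basic},
\begin{equation}\label{center}
|\bar x-\xi|\lesssim\HH^{2/5}\sqrt I .
\end{equation}

\begin{prop}\label{prop:upper}
For $T$ large and $t\in[T,2T]$, with $\ell:=\ell(\theta(2T))$,
\begin{equation}\label{Istep}
I(t)\le I(T)+\int_T^tm+C\ell^{-2/5}I^*(2T).
\end{equation}
As a consequence $I^*(t)\le t^{\gamma+o(1)}$ and $\ell(\theta(t))\simeq\log t$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
We rescale so that $T=1$ and write $\theta:=\theta(2T)$, which is small. On $[1,2]$ we have $I\lesssim\theta$ and $\sup E+\int D\lesssim\theta\ell^{1/10}$.

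\smallskip\noindent{\sl Step 1. The center of mass.} Let $\chi$ be smooth, with $\chi=1$ on $[\frac14,\infty)$ and $\chi=0$ on $(-\infty,\frac18]$. Let $\psi(x):=x_1\chi(\log|x|/\log\theta)$. Then $\psi=x_1$ for $|x|\le\theta^{1/4}$, $\psi=0$ for $|x|\ge\theta^{1/8}$, and
$$
|\nabla\psi|\lesssim1,\qquad\|\nabla\psi\|_2\lesssim\theta^{1/8},\qquad\|\Delta\psi\|_2\lesssim\ell^{-1/2}.
$$
Since $\int f(x-\bar x)=0$, Chebyshev's inequality gives
$$
\int f\,\psi(x-\bar x)=O(\theta^{3/4}),\qquad\int f\,\nabla\psi(x-\bar x)=8\pi e_1+O(\theta^{1/2}).
$$
We use $\psi(x-\bar x(t))$ in \eqref{weak}, together with $|\bar x'|\lesssim\sqrt D$, and we find
$$
|\bar x_1(t)-\bar x_1(1)|\lesssim\theta^{3/4}+\theta^{1/8}\sup\sqrt E+\int_1^2\big[(\ell^{-1/2}+\theta^{1/2})\sqrt D+\theta^{1/8}D\big]\lesssim\sqrt\theta\,\ell^{-2/5}.
$$
The same bound holds for the second coordinate.

\smallskip\noindent{\sl Step 2. The variance.} Lemma~\ref{lem:near}-(2) with $R^2=\theta^{1/2}$ gives $\lambda^2\lesssim\theta/\ell$. At mass $8\pi$ the parabolic-elliptic terms cancel in the virial identity, so that
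$$
\frac d{dt}\int f|x-\bar x|^2=2\int f(x-\bar x)\cdot\big(\nabla W-\nabla W(\bar x)+\nabla\omega-\overline{\nabla\omega}\big).
$$
By \eqref{Wshift}, the terms in $W$ give $m+O(\theta^{3/2})$. By Lemma~\ref{lem:near}-(3),(4) and \eqref{center}, the terms in $\omega$ are $O((\lambda+\HH^{2/5}\sqrt\theta)\sqrt D)$. Their time integral is $O(\theta\ell^{-2/5})$. Since $I=8\pi|\bar x|^2+\int f|x-\bar x|^2$, this proves \eqref{Istep}.

Finally, $m\le\gamma I/t$ and Gr\"onwall's lemma give $I^*(2T)\le(2^\gamma+o(1))I^*(T)$. The last claims follow, because $\gamma<1$ and $I^*\gtrsim1$.
\end{proof}

In particular $\theta+E\le t^{\gamma-1+o(1)}$. We also need a rough lower bound.

\begin{lem}\label{lem:lower}
For $t$ large, $\int f\min(|x-\xi|^2,t)\ge t^{-11/10}$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
For a probability density $\phi_1$, we set
$$
\mathcal R(\phi_1):=\frac14\int\phi_1\Big|\nabla\log\phi_1+\frac y2+\big(4-a(|y|^2)\big)\frac y{|y|^2}\Big|^2dy .
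$$
For $\phi_1=\frac1{128\pi}|y|^4e^{-|y|^2/4}$, the bound $0\le a\le4$ gives $\mathcal R(\phi_1)\le16\int\phi_1|y|^{-2}=2$. Truncating $\sqrt{\phi_1}$, we find $\phi_1$ with $\sqrt{\phi_1}\in C_c^\infty(\R^2\setminus\{0\})$ and $\mathcal R(\phi_1)<2.05$. We apply Lemma~\ref{lem:nash} to $\phi=t^{-1}\phi_1(x/\sqrt t)$ and $\mathbf v=x/2t$. Since $\lambda+|\xi|=o(\sqrt t)$, we have $\nabla\kappa*Q=-4x/|x|^2+o(t^{-1/2})$ on the support of $\phi$. With \eqref{basic} and $E\to0$, we deduce $t\mathcal N'\le\mathcal R(\phi_1)+o(1)$. The mass of $f$ on this support is thus at least $c\,t^{-2.05}$, and $|x-\xi|\simeq\sqrt t$ there.
\end{proof}

\section{The virial identity}\label{sec:Vir}

\subsection{Modulation}
We first make a differentiable choice of the bubble.

\begin{lem}\label{lem:mod}
There are $T_0$ and $C^1$ functions $\lambda,\xi$ on $[T_0,\infty)$ such that $H(f|Q_{\lambda,\xi})\lesssim\HH$ and $|\lambda'|+|\xi'|\lesssim d$.
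\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:mod}]
We impose $\int f\,S((x-\xi)/\lambda)\,dx=0$. Fix a large $t$ and rescale so that the bubble of Lemma~\ref{lem:stab} is $Q_{1,0}$. Then $\|f-Q_{1,0}\|_1\lesssim\sqrt\HH$. For $f=Q_{1,0}$ the condition holds at $(1,0)$, and its Jacobian matrix is diagonal and invertible, up to the order of the columns. The function $S((x-\xi)/\lambda)$ and its derivatives in $(\lambda,\xi)$ are bounded. Hence there is a unique solution $(\lambda,\xi)$ near $(1,0)$, and it lies at distance $O(\sqrt\HH)$. It is $C^1$ in time by the implicit function theorem. Differentiating the condition gives $|\lambda'|+|\xi'|\lesssim\int f|\jj|\lesssim d$. Finally,
$$
H(f|Q_{\lambda,\xi})=H(f|Q_{1,0})+H(Q_{1,0}|Q_{\lambda,\xi})+\int(f-Q_{1,0})\log\frac{Q_{1,0}}{Q_{\lambda,\xi}}\lesssim\HH .\qedhere
$$
\end{proof}

We use this bubble from now on, and all the previous estimates remain valid for it. We write $s:=\log t$.

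Let us describe $p$ when $\gamma>0$. After division by $z$, the equation \eqref{ode} has analytic coefficients on $[0,\infty)$, and its zero order coefficient is negative. Up to exponentially small coefficients, it is Kummer's equation in the variable $z/4$. It has therefore two solutions which behave at infinity, together with their derivatives, like $z^{-\gamma}$ and $z^{\gamma-2\alpha}e^{z/4}$. By the maximum principle, the first one is positive and has a negative derivative on $[0,\infty)$. Thus $p$ is well defined, $k>0$, $p\simeq(1+z)^{-\gamma}$ and $|p'|\lesssim(1+z)^{-1}$.

For all $\gamma\in[0,1)$, the function $\varphi_*(z):=\int_0^zp$ satisfies $\log(1+z)\lesssim\varphi_*\le z$. Integrating \eqref{ode}, we get
\begin{equation}\label{phistar}
\varphi_*-z\varphi_*'+4z\varphi_*''-4\varphi_*'+4+2a\varphi_*'=\gamma\varphi_* .
\end{equation}
We define
$$
V:=\int f|x-\xi|^2,\qquad J:=t\int f\,\varphi_*\Big(\frac{|x-\xi|^2}t\Big),\qquad J^*(t):=\sup_{[T_0,t]}J .
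$$
We have $J\le V\lesssim I$, and $J=V$ when $\gamma=0$.

\begin{lem}\label{lem:J}
For $t$ large,
\begin{equation}\label{Jbounds}
J\gtrsim t^{-11/10},\qquad\lambda^2\lesssim J/s,\qquad\HH+\lambda^2/t\lesssim s\sqrt J\,d,\qquad I^*\le e^{Cs^{3/5}}J^* .
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:J}]
The first bound is Lemma~\ref{lem:lower}. Lemma~\ref{lem:near}-(1) gives $\lambda^2\lesssim J$. Lemma~\ref{lem:near}-(2) with $R^2=t^cJ$ then gives the second bound, since $t^c\HH\le1$ and $R^2\le t$ for $c$ small.

Next, $J\lesssim I^*$ implies $\lambda^2/t\lesssim J/t\lesssim\sqrt J\,d$. We apply Proposition~\ref{prop:loj} with $x_1=\xi$ and $R^2=\sqrt J/d\lesssim t$. By concavity of the logarithm, $\Lambda\lesssim J/R^2$. Hence $\HH\lesssim\Theta(\sqrt J\,d)$, which proves the third bound because $\sqrt J\,d\ge t^{-2}$.

Finally, $tm\lesssim J+\HH^{4/5}I$ by \eqref{center}. Thus \eqref{Istep} implies
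$$
I^*(2T)\le\big(1+C(\log T)^{-2/5}\big)\big(I^*(T)+CJ^*(2T)\big),
$$
and we iterate this inequality.
\end{proof}

\subsection{The main identity}
We use weights $\phi:=\tau\varphi(z)$, with $z:=|x-\xi|^2/\tau$, of three kinds:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\varphi=\varphi_*$ and $\tau=t$, for which $\int f\phi=J$;
\item $\varphi(z)=z$ and $\tau=t$, for which $\int f\phi=V$;
\item $\varphi(z)=4(1-e^{-z/4})$ and $\tau=T'-t$, for a constant $T'$ such that $\tau\ge te^{-s^{4/5}}$ on the time interval under consideration.
\end{enumerate}
In each case $\varphi$ is concave and increasing, $\varphi(0)=0$, $\varphi'(0)=1$ and $|\varphi''|\lesssim(1+z)^{-1}$. We set
$$
G:=4z\varphi''-4\varphi'+4,\qquad\mathcal L\varphi:=\tau'(\varphi-z\varphi')+G+2a(|x-\xi|^2/t)\,\varphi' .
$$

\begin{prop}\label{prop:vir}
Let $T$ be large and $\theta:=\theta(T)$. Let $M:=\sup_{[T/2,T]}J$ in case \textnormal{(i)} and $M:=\sup_{[T/2,T]}V$ otherwise. For $T/2\le t_1\le t_2\le T$,
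$$
\Big[\int f\phi+16\pi\eps\lambda^2\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(\int f\,\mathcal L\varphi+32\pi\varphi''(0)\frac{\lambda^2}\tau\Big)dt+\mathrm{Err},
$$
where $|\mathrm{Err}|\le T^{o(1)}\big(M\theta^{1/28}+T\theta^{9/4}\big)$, uniformly in $t_1$, $t_2$ and $T'$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:vir}]
We call a function of time \emph{negligible} if it is bounded by
$$
T^{o(1)}\Big(\sqrt M\,d\,\big(\HH+\lambda^2/t\big)^{2/5}+\theta^{1/5}M/T\Big).
$$
By \eqref{Jbounds} and \eqref{decay}, the integral of the first term over $[T/2,T]$ is at most
$$
T^{o(1)}M^{7/10}\int_{T/2}^Td^{7/5}\le T^{o(1)}M^{7/10}T^{3/10}\theta^{7/10}=T^{o(1)}(M\theta^{1/28})^{7/10}(T\theta^{9/4})^{3/10}.
$$
Negligible terms can thus be included in $\mathrm{Err}$. We start from
$$
\frac d{dt}\int f\phi=\tau'\int f(\varphi-z\varphi')+\int f(\Delta\phi+\nabla\phi\cdot\nabla\kappa*f)+\int f\nabla\phi\cdot(\nabla W+\nabla\omega-\xi').
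$$
We shall apply Lemma~\ref{lem:near}-(4) to $h=|\nabla\phi|/2$ and to $h=\min(|x-\xi|,\sqrt\tau)$. For both, $M_h^2\lesssim M$.

\smallskip\noindent{\sl Step 1. The parabolic-elliptic terms.} Take coordinates in which $\xi=0$ and $\tau=1$. Let $A(x):=\varphi'(|x|^2)-1$. We symmetrize the interaction term and use $\int f=8\pi$, together with
$$
(\nabla\phi(x)-\nabla\phi(y))\cdot(x-y)=(2+A(x)+A(y))|x-y|^2+(A(x)-A(y))(|x|^2-|y|^2).
$$
This gives
\begin{equation}\label{PE}
\int f(\Delta\phi+\nabla\phi\cdot\nabla\kappa*f)=\int fG+\frac1{4\pi}\iint K(x,y)f(x)f(y),
\end{equation}
where
$$
K(x,y):=A(x)+A(y)-(A(x)-A(y))\frac{|x|^2-|y|^2}{|x-y|^2}.
$$
We have $|K|\lesssim\min(|x|,1)\min(|y|,1)$. For $|y|\le|x|/2$, this follows from $|A(x)|\lesssim\min(|x|^2,1)$ and from the fact that the quotient is $1+O(|y|/|x|)$. For $|y|\simeq|x|$, it follows from the bound on $\varphi''$.

In the original variables, replacing $f$ by $Q$ in the double integral therefore costs $O(\HH^{2/5}M/\tau)$, which is negligible. The identity \eqref{PE} also holds for $Q$, and its left-hand side then vanishes because $Q$ is stationary. With $\mu:=\lambda^2/\tau$, we obtain
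$$
\frac1{4\pi}\iint K\,Q\,Q=-\int QG=-8\pi\mu\int_0^\infty\frac{G(z)}{(z+\mu)^2}dz=32\pi\varphi''(0)\mu+O(\mu^{3/2}).
$$
Here we used $|G|\lesssim\min(z^2,1)$ and $G/z^2=4\big((\varphi'-1)/z\big)'$. The remainder is negligible.

\smallskip\noindent{\sl Step 2. The drift terms.} By \eqref{Wshift}, we may replace $\nabla W(x)$ by $\nabla W(x-\xi)+\nabla W(\xi)$, with a negligible error $O(\sqrt\theta M/T)$. The first of these two terms produces $2\int f\,a(|x-\xi|^2/t)\varphi'$. The constant vector $\nabla W(\xi)+\overline{\nabla\omega}-\xi'$ is $O(d)$, by \eqref{basic} and Lemma~\ref{lem:mod}. It multiplies $\int f\nabla\phi=\int(f-Q)\nabla\phi=O(\HH^{2/5}\sqrt M)$, and the product is negligible.

There remains $\int f\nabla\phi\cdot(\nabla\omega-\overline{\nabla\omega})$. We replace $f$ by $Q$ with Lemma~\ref{lem:near}-(4). We then replace $\nabla\phi$ by $2(x-\xi)$, using $|1-\varphi'|\lesssim z^{2/5}$ and Lemma~\ref{lem:near}-(3) with $b=9/5$. Both errors are negligible. Since $2(x-\xi)Q=-\nabla(8\lambda^2/\rho^2)$, we are left with
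$$
X:=\int\frac{8\lambda^2}{\rho^2}\,\Delta\omega .
$$

\noindent{\sl Step 3. The term $X$ is a time derivative.} Let $\psi_1$ be the radial function with $\psi_1(0)=0$ and $y\cdot\nabla\psi_1=4\log(1+|y|^2)$, so that $\Delta\psi_1=8\la y\ra^{-2}$. Let $\Psi$ be $\psi_1$ multiplied by a smooth radial cut-off at the radius $B:=\theta^{-4/5}$. We set $\psi:=\lambda^2\Psi(y)$ with $y:=(x-\xi)/\lambda$. Then
$$
\partial_t\psi=\lambda\lambda'(2\Psi-y\cdot\nabla\Psi)-\lambda\xi'\cdot\nabla\Psi .
$$
Up to factors $\log^2B=T^{o(1)}$, we have
$$
\|\psi\|_\infty+\|\nabla\psi\|_2\lesssim\lambda^2,\quad\|\partial_t\psi\|_\infty\lesssim\lambda d,\quad\|\partial_t\psi\|_2\lesssim B\lambda^2d,\quad\|\Delta\psi-8\lambda^2/\rho^2\|_2\lesssim\lambda/B .
$$
We also have
$$
\int Q\,\partial_t\psi-\frac d{dt}\int Q\psi=-\lambda\lambda'\int Q_{1,0}\,y\cdot\nabla\Psi=-\lambda\lambda'\big(32\pi+O(1/B)\big).
$$
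Inserting $\psi$ in \eqref{weak}, we therefore get
$$
X=-16\pi\eps(\lambda^2)'+\eps\frac d{dt}\int(\Delta\omega-f+Q)\psi+T^{o(1)}O\big(\lambda d/B+B\lambda^2d^2+\lambda d\sqrt\HH\big).
$$
The integral under the time derivative is at most $T^{o(1)}M\sqrt\theta$ in absolute value. The last remainder is negligible. The time integrals of the other two remainders are at most $T^{o(1)}$ times
$$
\sqrt{MT}\,\theta^{13/10}+M\theta^{1/5}\lesssim M\theta^{1/5}+T\theta^{12/5}.
$$
This ends the proof.
\end{proof}

\section{Proof of the main theorems}\label{sec:Proof}

We prove Theorems~\ref{th1} and~\ref{th2} together. Global existence was obtained in Proposition~\ref{prop:energy}. The bounds on $\|f-Q\|_1$ and $|\xi|$ follow from \eqref{ent}, \eqref{basic}, \eqref{decay} and Proposition~\ref{prop:upper}. It remains to compute $\lambda$ and to prove the uniform convergence.

\smallskip\noindent{\sl Step 1. The equation for $J$.} By \eqref{phistar}, Proposition~\ref{prop:vir} reads in case (i)
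\begin{equation}\label{Jeq}
\big[J+16\pi\eps\lambda^2\big]_{t_1}^{t_2}=\int_{t_1}^{t_2}(\gamma J-32\pi k\lambda^2)\frac{dt}t+\mathrm{Err}.
\end{equation}
We claim that
\begin{equation}\label{Err}
J^*\lesssim J,\qquad|\mathrm{Err}|\lesssim T^{-c}J(T).
\end{equation}

Suppose first that $I^*\le t^{o(1)}$. Then $T\theta^{9/4}\le T^{-5/4+o(1)}$, so that $|\mathrm{Err}|\le T^{-c}M$ by the first bound in \eqref{Jbounds}. Since $\lambda^2\lesssim J/s$, \eqref{Jeq} gives $J(t_2)=(t_2/t_1)^\gamma J(t_1)(1+o(1))$.

If $\gamma=0$, this case occurs by Proposition~\ref{prop:upper}. The relative variation of $J+16\pi\eps\lambda^2$ on $[T/2,T]$ is then $O(T^{-c})$, which is summable over dyadic intervals. Hence
\begin{equation}\label{Vinf}
V=J\to V_\infty\in(0,\infty)\qquad\text{if }\gamma=0,
\end{equation}
and \eqref{Err} holds.

If $\gamma>0$, then $J$ is unbounded. Otherwise \eqref{Jbounds} would give $I^*\le t^{o(1)}$, and we have just seen that $J$ would grow by a factor $2^\gamma+o(1)$ on each dyadic interval. Next, $T\theta^{9/4}=I^*\theta^{5/4}\le T^{-c}J^*(T)$ by \eqref{Jbounds}. Therefore
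$$
J(t)=(2t/T)^\gamma J(T/2)+o(J^*(T)),\qquad t\in[T/2,T].
$$
For $T$ large, $J^*(T/2)\le2J(T/2)$ thus implies $J^*(T)\le(2+o(1))J(T/2)\le2J(T)$. Starting from a large time at which $J=J^*$, we obtain \eqref{Err} by induction.

In both cases, $\log(t^{-\gamma}J)$ now varies by $O(1/s)$ on each dyadic interval. With \eqref{Jbounds} and \eqref{decay}, we obtain
\begin{equation}\label{rough}
\log J=\gamma s+O(\log s),\qquad V+I^*+t\HH\le e^{Cs^{3/5}}J .
\end{equation}
In particular, $|\mathrm{Err}|\lesssim T^{-c}J(T)$ holds for the three kinds of weights.

\smallskip\noindent{\sl Step 2. The far region, when $\gamma>0$.} Let $Y:=V-J$ and $z:=|x-\xi|^2/t$. Since $p'<0$, we have
$$
z-\varphi_*(z)\simeq\min(z^2,z)\simeq\gamma z-2a(z).
$$
Subtracting case (i) from case (ii) in Proposition~\ref{prop:vir}, we get for some $c_1\in(0,\gamma)$
$$
[Y]_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(\frac{\gamma Y+32\pi k\lambda^2}t-\int f(\gamma z-2a)\Big)dt+\mathrm{Err}\le(\gamma-c_1)\int_{t_1}^{t_2}\frac Yt\,dt+C\frac{J(T)}{\log T}.
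$$
Hence $Y(T)\le2^{\gamma-c_1}Y(T/2)+CJ(T)/\log T$, while $J(T)=(2^\gamma+o(1))J(T/2)$. By iteration,
\begin{equation}\label{Y}
\int f\min\big(|x-\xi|^4/t,|x-\xi|^2\big)\simeq Y\lesssim J/s .
\end{equation}

\noindent{\sl Step 3. The intermediate region.} Fix $T$ large, and set $s:=\log T$, $R^2:=Te^{-s^{4/5}}$ and $\tau:=T+R^2-t$. Let $\phi$ be the corresponding weight of kind (iii), and for $t\le T$ let
$$
U(t):=V-\int f\phi\simeq\int f\min\big(|x-\xi|^4/\tau,|x-\xi|^2\big).
$$
For this weight, $\tau'(\varphi-z\varphi')+G=0$ and $\varphi''(0)=-\frac14$. Subtracting case (iii) from case (ii), we find on each dyadic interval
$$
[U]_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(\frac{8\pi\lambda^2}\tau+2\int f\,a(|x-\xi|^2/t)(1-e^{-z/4})\Big)dt+\mathrm{Err}.
$$
The second term under the time integral is $O(\gamma U/t)$. Moreover
$$
\int_{T/2}^T\frac{\lambda^2}\tau\,dt\lesssim\frac{J(T)}s\log\frac T{R^2}=J(T)\,s^{-1/5}.
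$$
If $\gamma>0$, \eqref{Y} gives $U(T/2)\lesssim J(T)/s$, and Gr\"onwall's lemma yields $U(T)\lesssim J(T)s^{-1/5}$.

If $\gamma=0$, we fix a large $T_1$ and sum over the dyadic intervals covering $[T_1,T]$. Since $\lambda^2\lesssim1/\log t$, we get
$$
U(T)\le U(T_1)+Cs^{-1/5}+CT_1^{-c}.
$$
As $T\to\infty$ we have $\tau(T_1)\to\infty$, so that $U(T_1)\to0$ by dominated convergence. Since $T_1$ is arbitrary, $U(T)\to0$.

We have proved that, at time $T$,
\begin{equation}\label{inner}
\int f\phi=J\,(1+O(r)),
\end{equation}
where $r=s^{-1/5}$ if $\gamma>0$, and $r=o(1)$ if $\gamma=0$. We may assume $r\ge s^{-1/5}$.

\smallskip\noindent{\sl Step 4. The scale.} At time $T$ we have $0\le\phi\le4R^2$. By \eqref{ent} and \eqref{rough},
$$
\Big|\Big(\int f\phi\Big)^{1/2}-\Big(\int Q\phi\Big)^{1/2}\Big|^2\lesssim R^2\HH\le e^{-s^{4/5}+Cs^{3/5}}J .
$$
A direct computation gives $\int Q\phi=8\pi\lambda^2(\log(R^2/\lambda^2)+O(1))$. Hence \eqref{inner} implies $8\pi\lambda^2\log(R^2/\lambda^2)=J(1+O(r))$. With \eqref{rough}, we deduce $\log\lambda^2=\gamma s+O(\log s)$, and then
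\begin{equation}\label{law}
8\pi(1-\gamma)\,\lambda^2\log t=J\,(1+O(r)).
\end{equation}
When $\gamma=0$, \eqref{Vinf} and \eqref{law} give the law of Theorem~\ref{th1}.

When $\gamma>0$, we set $\widetilde J:=J+16\pi\eps\lambda^2$ and insert \eqref{law} in \eqref{Jeq}. Since $\gamma J-32\pi k\lambda^2=\gamma\widetilde J-8\pi(2\eps\gamma+4k)\lambda^2$, we obtain
$$
[\widetilde J\,]_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(\gamma-\frac{\beta-1}{\log t}\Big)\widetilde J\,\frac{dt}t+O\big((\log T)^{-6/5}\widetilde J(T)\big).
$$
The logarithm of $t^{-\gamma}(\log t)^{\beta-1}\widetilde J$ therefore varies by $O(n^{-6/5})$ on $[2^n,2^{n+1}]$, and it converges. With \eqref{law}, this is the law of Theorem~\ref{th2}.

\smallskip\noindent{\sl Step 5. Uniform convergence.} By these laws, Lemma~\ref{lem:reg} applies with the radius $\lambda(T)/2$ for all large $T$. The functions $\lambda^2f(T,\xi+\lambda\,\cdot)$ are thus bounded in $C^{1/2}$. They converge to $Q_{1,0}$ in $L^1$, hence uniformly. This completes the proof of both theorems. \qed

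\end{document}
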